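\documentclass{amsart}
\usepackage{amssymb, mathtools, enumitem}
\usepackage[pdfborder={0 0 0}]{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem*{coralpha}{Corollary}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\Can}{\mathcal{C}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\id}{\operatorname{id}}

\title{Dehn functions of R\"over--Nekrashevych groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Dehn function of R\"over's simple group is quadratic up to a power of the logarithm. We also settle a problem of Zaremsky on R\"over--Nekrashevych groups $V_d(G)$. The Dehn function of $V_d(G)$ is polynomially controlled by that of $G$ when $G$ is finite-state, but it can be exponential when $G$ is infinite cyclic.
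\end{abstract}

\maketitle

\section{Introduction and statement of results}

A group $G$ of automorphisms of the rooted $d$-ary tree is \emph{self-similar} if it contains the \emph{sections} of its elements, that is, the automorphisms they induce on the subtrees below the vertices. Together with the Higman--Thompson group $V_d$, it generates the \emph{R\"over--Nekrashevych group} $V_d(G)$ of homeomorphisms of the boundary of the tree~\cite{Roever, Nek04}. This group is finitely presented if $G$ is finitely presented~\cite{Scott} or contracting~\cite{Nek18}. The first Grigorchuk group gives \emph{R\"over's group}, a finitely presented simple group that contains a torsion group of intermediate growth.

We study the Dehn function $\delta_{V_d(G)}$. Zaremsky~\cite[Introduction]{Zaremsky} posed the problem of bounding it from above. He suspected that it is always bounded by some combination of $\delta_{V_d}$ and $\delta_G$. We show that this is false in general, and that it becomes true once the growth of sections is taken into account. For R\"over's group, where $G$ is not finitely presented, we determine the isoperimetric exponent.

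We write $f\preccurlyeq g$ if $f(n)\le Cg(Cn)+Cn+C$ for some constant $C$, and $f\approx g$ if also $g\preccurlyeq f$. Logarithms are taken to base $2$.

\subsection{Results and applications}

A tree automorphism is \emph{finite-state} if it has finitely many distinct sections. It is a \emph{bounded automaton} if, in addition, the number of vertices per level with non-trivial section is bounded.

\begin{thmalpha}\label{thm:A}
Let $G$ be a self-similar group generated by finitely many bounded automata. Then
\[ n^2\preccurlyeq \delta_{V_d(G)}(n)\preccurlyeq n^2(\log n)^9. \]
In particular, these bounds hold for R\"over's group.
\end{thmalpha}

The theorem also applies to the Gupta--Sidki groups, the Basilica group and the trivial group. We do not know whether the logarithmic factor can be removed.

The next result is the negative answer to Zaremsky's problem.

\begin{thmalpha}\label{thm:B}
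Let $a$ be the automorphism of the binary tree with $a(0w)=1w$ and $a(1w)=0\,a^3(w)$. Then $G=\langle a\rangle$ is self-similar and infinite cyclic, and $\delta_{V_2(G)}(n)\approx 2^n$.
\end{thmalpha}

Here $\delta_G$ is linear and $\delta_{V_2}$ is polynomially bounded. So no function built from them by sums, products and compositions bounds $\delta_{V_2(G)}$. What they miss is the \emph{section growth} $\sigma_G(n)$. Given a finite generating set of $G$, this is the least integer $\ge1$ that bounds the word lengths of all sections of generators at levels at most $n$.

\begin{thmalpha}\label{thm:C}
Let $G$ be a finitely presented self-similar group. Then $\delta_{V_d(G)}\preccurlyeq F\cdot(\log F)^7$, where
\[ F(n)=n^4\sigma_G(n)^2+n^2\,\delta_G\bigl(n\,\sigma_G(n)\bigr). \]
If $G$ is finite-state, one may take $F(n)=n^4+n\,\delta_G(n)$.
\end{thmalpha}

In~\cite{Zaremsky}, finite-state actions of the Baumslag--Solitar groups $BS(1,m)$, $m\ge 2$, are used to produce simple subgroups of finite index in $V_{m+2}(BS(1,m))$ whose Dehn functions are at least exponential. The upper bound is left open there. Since $BS(1,m)$ has exponential Dehn function~\cite{Gersten}, Theorem~\ref{thm:C} supplies it.

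\begin{coralpha}
The simple groups constructed in~\cite{Zaremsky} have Dehn function $\approx 2^n$.
\end{coralpha}

The groups $G$ in Theorem~\ref{thm:A} are contracting. Contraction alone does not give any uniform bound on the exponent.

\begin{thmalpha}\label{thm:D}
Let $c\ge2$. The free nilpotent group $G$ of rank $2$ and class $c$ has a faithful contracting self-similar action for which
\[ n^{c+1}\preccurlyeq\delta_{V_d(G)}(n)\preccurlyeq n^{c+2}(\log n)^7. \]
\end{thmalpha}

\subsection{The framework}

All four theorems are proved in a $2$-complex $K$ on which $V_d(G)$ acts (Definition~\ref{def:K}). It is built from a finite generating set of $G$ and finitely many relations, which need not define $G$. A vertex is a partition of the Cantor set into parametrized pieces, and its \emph{height} is the number of pieces. The action on the subcomplex $K_b$ of height at most $b$ is proper and cocompact, so the Dehn function has to be computed there. Loops are much easier to fill in $K$, where pieces can be subdivided at will. Our main tool says that the two problems differ only by logarithms.

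\begin{thmalpha}\label{thm:E}
Let $G$ be a finitely generated self-similar group and let $b$ be sufficiently large. Let $\rho(n)$ be the supremum of $n+\Area_K(\gamma)$ over all edge loops $\gamma$ of length at most $n$ in $K_b$. If $\rho$ takes finite values, then $V_d(G)$ is finitely presented and
\[ \rho\preccurlyeq\delta_{V_d(G)}\preccurlyeq\rho\cdot(\log\rho)^7. \]
\end{thmalpha}

Lowering a filling by one unit of height at a time can multiply its area by a constant in each step. Instead, we place all pieces that occur in the filling at the leaves of one balanced binary tree and merge them towards the root. A $2$-cell involves boundedly many pieces, so only logarithmically many merges have to be undone to perform it. A local version of this procedure replaces height $h$ by height $O(\log h)$, and can be iterated.

We turn to earlier work. Thompson's groups $F$ and $T$ have quadratic Dehn functions, by Guba~\cite{Guba06} and Migliorini~\cite{Migliorini}. For $V=V_2$, Guba's bound $n^{11}$ from~\cite{Guba00} was recently improved to $n^6$ by Lorrain~\cite{Lorrain}. The work closest to ours is that of Weis~\cite{Weis}. He proves polynomial bounds for filling functions of sublevel sets in CAT(0) cube complexes and applies them to Higman--Thompson groups and certain R\"over--Nekrashevych groups. His results cover higher dimensions, which we do not treat. What we add is a comparison with only logarithmic loss, as the optimal exponent in Theorem~\ref{thm:A} requires, and the lower bounds of Theorems~\ref{thm:B} and~\ref{thm:D}.

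Several ingredients are borrowed. The complex $K$ is a variant of the Stein--Farley complex~\cite{Stein, Farley}; versions for R\"over--Nekrashevych groups appear in~\cite{BM, SWZ}. Trees of logarithmic depth enter Birget's estimate of word length in $V$~\cite{Birget}. Asking that an arrangement depend only on the stored set, and change little with it, is the theme of history-independent data structures; see for instance~\cite{BKPTW}. Cutting a loop dyadically into triangles is a standard device, used for Thompson's groups by Guba. Our lower bounds adapt the classical arguments for Baumslag--Solitar groups~\cite{Gersten} and for nilpotent groups~\cite{BMS, Pittet}.

\section{The complex of frames}

We fix notation and define the complex $K$.

\subsection{Charts and frames}

Let $d\ge2$, $X=\{0,\dots,d-1\}$ and $\Can=X^{\bbN}$. For a finite word $u\in X^*$, let $\iota_u\colon\Can\to\Can$ be the map that prepends $u$. Let $G$ be a self-similar group, regarded as a group of homeomorphisms of $\Can$. The section $g|_u\in G$ is determined by
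\[ g\,\iota_u=\iota_{g(u)}\,g|_u. \]

\begin{defn}
A \emph{chart} is an injective map $f\colon\Can\to\Can$ for which $\Can$ has a finite partition into sets $\iota_u(\Can)$ such that each $f\iota_u$ has the form $\iota_vg$ with $v\in X^*$ and $g\in G$. A \emph{frame} is a finite set $B$ of charts whose images partition $\Can$. Its \emph{height} is $|B|$.
\end{defn}

The bijective charts form the group $\Gamma=V_d(G)$, so the frames of height one are the elements of $\Gamma$. To \emph{split} a chart $f$ of a frame is to replace it by $f\iota_0,\dots,f\iota_{d-1}$. Conversely, any $d$ distinct charts $f_0,\dots,f_{d-1}$ of a frame can be \emph{merged} into the chart $f$ with $f\iota_x=f_x$.

A partition of $\Can$ into sets $\iota_u(\Can)$ has cardinality $1$ modulo $d-1$. It follows that the same holds for the height of a frame. Hence every frame can be merged to height one. The group $\Gamma$ acts on frames by postcomposition, with finite stabilizers. Merging two frames in the same pattern shows that it is transitive on the frames of a given height.

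\subsection{The cells}

Assume that $G$ is finitely generated. Fix a finite symmetric generating set $S$, which may contain $1$. For $s\in S$ and $x\in X$ fix a word $W(s,x)$ in $S$ representing $s|_x$. Fix also a finite set $R$ of words in $S$ that are trivial in $G$, including all such words of length at most two.

\begin{defn}\label{def:K}
The vertices of $K$ are the frames. For each frame $B$ and each $f\in B$, the following oriented edges start at $B$: a \emph{splitting edge}, which splits $f$, and for each $s\in S$ an \emph{$s$-edge}, which replaces $f$ by $fs$. We call them the \emph{moves at $f$}. There are three kinds of $2$-cells at each frame $B$.
\begin{enumerate}[label=\upshape(\roman*)]
\item For two moves at distinct charts of $B$, a \emph{square} identifies the two orders of performing them.
\item For $f\in B$ and $s\in S$, a \emph{recursion cell} identifies two paths. The first replaces $f$ by $fs$ and then splits $fs$. The second splits $f$ and then, for $x=0,\dots,d-1$, reads $W(s,x)$ at the chart $f\iota_{s(x)}$.
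\item For $f\in B$ and $r\in R$, a \emph{relator cell} is attached along the loop that reads $r$ at $f$.
\end{enumerate}
For real $h\ge1$, let $K_h$ consist of the cells all of whose vertices have height at most $h$.
\end{defn}

The charts consumed or produced by the moves of an edge or a $2$-cell are its \emph{active} charts. The other charts of its vertices are \emph{inactive}, and they are the same at all its vertices. The number of active charts and the perimeter of a cell are uniformly bounded.

The complex $K$ is connected. Indeed, a bijective chart splits into charts $\iota_vg$, these can be changed to the charts $\iota_v$ along $s$-edges, and the latter merge to the identity. The action of $\Gamma$ on $K_h$ is proper and cocompact. So if $K_h$ is simply connected, then $\Gamma$ is finitely presented and $\delta_\Gamma$ is equivalent to the Dehn function of $K_h$; see~\cite{Alonso}.

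The \emph{area} of a loop is the least number of $2$-cells in a van Kampen diagram for it. The \emph{cost} of a homotopy is the number of $2$-cells it uses. If $\omega$ is a real $1$-cochain with $|\omega(\partial\tau)|\le M$ for every $2$-cell $\tau$, then every loop $\gamma$ satisfies
\begin{equation}\label{eq:stokes}
|\omega(\gamma)|\le M\cdot\Area_K(\gamma).
\end{equation}
This will be the source of our lower bounds.

\section{Lowering the height of a filling}

In this section we prove Theorem~\ref{thm:E}. The symbol $\lesssim$ and the letter $C$ refer to constants that depend only on $G$, $S$, $W$ and $R$.

\subsection{Packing a frame}

Let $U$ be a finite set of charts. Identify it with a set of leaves of the complete ordered binary tree of depth $L=\lceil\log(|U|+1)\rceil$. For a frame $B\subseteq U$ we attach to each node $\nu$ a list $B(\nu)$ of at most $d-1$ charts.

If $\nu$ is a leaf, then $B(\nu)$ consists of $\nu$ when $\nu\in B$ and is empty otherwise. If $\nu$ is internal, we concatenate the lists of its two children. If the result has at least $d$ entries, we merge the first $d$ of them and say that $B$ \emph{merges at $\nu$}. The resulting list $B(\nu)$ has length at most $d-1$. It depends only on the charts of $B$ below $\nu$.

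An \emph{ideal} is a set $I$ of internal nodes that is closed under passing to parents. Let $\partial I$ be the set of nodes outside $I$ whose parent lies in $I$, and let $\partial\emptyset$ consist of the root. Then
\[ B^I=\bigcup_{\nu\in\partial I}B(\nu) \]
is a frame. Adding a node $\nu$ to $I$ splits one chart of $B^I$ if $B$ merges at $\nu$, and changes nothing otherwise. For the largest ideal $I_{\max}$ we recover $B$. Since $|\partial I|=|I|+1$, we have
\begin{equation}\label{eq:height}
|B^I|\le\min\bigl\{|B|,\ (d-1)(|I|+1)\bigr\}.
\end{equation}
In particular, $B^\emptyset$ has height one. A \emph{growth path} from $B^I$ to $B^J$, for $I\subseteq J$, is a path obtained by enlarging $I$ to $J$ through ideals, one node at a time.

Let $\tau$ be an edge or a $2$-cell whose vertices are subsets of $U$. Let $I(\tau)$ be the ideal of all proper ancestors of its active charts, so that $|I(\tau)|\lesssim L$. If $I\supseteq I(\tau)$, then every active chart belongs to $\partial I$, and no other node of $\partial I$ lies above an active chart. The lists at these other nodes are therefore the same for all vertices of $\tau$. Using them in place of the inactive charts, we obtain a cell $\tau^I$ with the same moves as $\tau$. Its vertices are the frames $B^I$, where $B$ is a vertex of $\tau$.

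\begin{lem}\label{lem:ladders}
Let $I\subseteq J$ be ideals.
\begin{enumerate}
\item For a frame $B\subseteq U$, any two growth paths from $B^\emptyset$ to $B^J$ are homotopic at cost at most $\min\{|B|,|J|\}^2$.
\item Let $e$ be an edge from $B\subseteq U$ to $B'\subseteq U$ with $I(e)\subseteq I$. Then $e^I$ and $e^J$ are joined by a ladder of at most $\min\{|B|,|J|\}$ squares whose sides are growth paths.
\end{enumerate}
All vertices used have the form $B^{I'}$ or $B'^{I'}$ with $I'\subseteq J$.
\end{lem}

\begin{proof}
The frame $B$ merges at no more than $\min\{|B|,|J|\}$ nodes of $J$.

Ad~(1). One order of adding the nodes can be changed into the other by exchanging consecutive incomparable nodes, each pair at most once. An exchange moves the path across a square if $B$ merges at both nodes. Otherwise it leaves the path unchanged.

Ad~(2). A node of $J\setminus I$ has no active chart of $e$ below it. Adding it either changes nothing or splits the same inactive chart at both ends of the edge. The second case gives a square.
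\end{proof}

\subsection{Packing paths and diagrams}

For an edge $e$ from $B\subseteq U$ to $B'\subseteq U$, choose a path $\bar e$ that follows a growth path from $B^\emptyset$ to $B^{I(e)}$, crosses $e^{I(e)}$, and follows a growth path backwards to $B'^\emptyset$. It has length $\lesssim L$ and lies in $K_{CL}$ by~\eqref{eq:height}. For an edge path $\alpha$, let $\bar\alpha$ be the concatenation of the paths $\bar e$.

\begin{lem}\label{lem:paths}
Let $\alpha$ be a path of length $n$ in $K_h$ whose vertices are subsets of $U$. If $\alpha$ is a loop, it is freely homotopic to $\bar\alpha$ in $K_h$ at cost $\lesssim nh^2$. If its endpoints have height one, the same holds for a homotopy relative to the endpoints.
\end{lem}

\begin{proof}
For each edge $e$ of $\alpha$, use the ladder between $e^{I(e)}$ and $e^{I_{\max}}=e$. At a vertex $B$ where two edges meet, this leaves a gap bounded by two growth paths from $B^\emptyset$ to $B$. Lemma~\ref{lem:ladders} bounds the cost of each ladder by $h$ and of each gap by $h^2$. At a frame of height one, all growth paths are constant.
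\end{proof}

\begin{lem}\label{lem:global}
Let $\gamma$ be a loop of length $n\ge1$ in $K_b$ with $\Area_K(\gamma)\le A$, and let $m=A+n+b$. Then $\gamma$ has area $\lesssim A(\log m)^2+nb^2$ in $K_{\max\{b,\,C\log m\}}$.
\end{lem}

\begin{proof}
Take a diagram for $\gamma$ of area at most $A$, and let $U$ be the union of the frames at its vertices. The diagram is connected, has $\lesssim A+n$ edges and has a vertex of height at most $b$. Hence $|U|\lesssim m$ and $L\lesssim\log m$.

Let $\tau$ be a $2$-cell of the diagram. We fill $\overline{\partial\tau}$ as follows. Start with $\tau^{I(\tau)}$. For each boundary edge $e$ we have $I(e)\subseteq I(\tau)$, and we attach the ladder between $e^{I(\tau)}$ and $e^{I(e)}$. At each corner $B$ there remain two growth paths from $B^\emptyset$ to $B^{I(\tau)}$, to which Lemma~\ref{lem:ladders}(1) applies. This filling has area $\lesssim L^2$, and it lies in $K_{CL}$ by~\eqref{eq:height}.

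Thus $\bar\gamma$ has area $\lesssim AL^2$ in $K_{CL}$. Lemma~\ref{lem:paths} connects $\gamma$ to $\bar\gamma$ inside $K_b$.
\end{proof}

The height in Lemma~\ref{lem:global} depends on the size of the whole diagram. To lower it further, we pack each cell separately.

\begin{lem}\label{lem:local}
Let $h\ge b\ge2$, and let $\gamma$ be a loop of length $n$ in $K_b$ that has area at most $A$ in $K_h$. Then $\gamma$ has area $\lesssim h^4(A+n)$ in $K_{\max\{b,\,C\log h\}}$. Moreover, frames of height one that are connected in $K_h$ are connected in $K_{C\log h}$.
\end{lem}

\begin{proof}
For each frame $B$, choose a path $p_B$ of splitting edges from a frame of height one to $B$. Let $e$ be an edge of $K_h$ from $B$ to $B'$. The path $p_B\,e\,p_{B'}^{-1}$ has length $\lesssim h$ and involves $\lesssim h$ charts. Pack it with respect to the set of these charts. We get a path $q_e$ in $K_{C\log h}$ of length $\lesssim h\log h$ with the same endpoints. This proves the last assertion. By Lemma~\ref{lem:paths}, the two paths are homotopic at cost $\lesssim h^3$, through frames of height at most $\max\{|B|,|B'|\}$.

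Now replace every edge $e$ of a diagram for $\gamma$ in $K_h$ by $q_e$. The boundary of a $2$-cell becomes a loop of length $\lesssim h\log h$ in $K_{C\log h}$ whose area in $K$ is $\lesssim h^3$. By Lemma~\ref{lem:global}, it has area $\lesssim h^4$ in $K_{C\log h}$, after enlarging $C$. The new outer boundary is freely homotopic to $\gamma$ in $K_b$ at cost $\lesssim nh^3$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:E}}

By Lemma~\ref{lem:local}, there is a constant $C_0$ such that the height $h$ of a filling can be replaced by $\max\{b,C_0\log h\}$, while the sum of area and length grows by a factor of at most $C_0h^4$. Let $b\ge3$ be so large that
\[ C_0\log h\le h^{1/10}\quad\text{and}\quad C_0\le h^{1/2}\qquad\text{for all }h>b. \]
Since $K$ is connected, iterating the last assertion of Lemma~\ref{lem:local} shows that $K_b$ is connected. From now on, constants may also depend on $b$.

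Let $\gamma$ be a loop of length $n\ge 2$ in $K_b$. Lemma~\ref{lem:global} gives a filling of area $\lesssim\rho(n)(\log\rho(n))^2$ and of height $h_0\lesssim\log\rho(n)$. Apply Lemma~\ref{lem:local} repeatedly until the height is $b$. The heights $h_0,h_1,\dots$ that exceed $b$ satisfy $h_{i+1}\le h_i^{1/10}$, so the total factor is at most
\[ \prod_i h_i^{9/2}\le h_0^{\frac92\cdot\frac{10}9}=h_0^5. \]
Hence $K_b$ is simply connected and its Dehn function is $\lesssim\rho\cdot(\log\rho)^7$. The lower bound holds because every filling in $K_b$ is a filling in $K$. \qed

\section{Common cones and the general upper bound}

We fix $b$ as above and start to estimate $\rho$. An $s$-edge traversed backwards can be replaced by an $s^{-1}$-edge at the cost of one relator cell. We therefore assume that all $s$-edges of a given path are traversed forwards.

A \emph{cone} of a frame $B$ is a set $Z=f\iota_u(\Can)$ with $f\in B$ and $u\in X^*$. It determines the chart $B_Z=f\iota_u$. To \emph{subdivide} $Z$ is to replace it by the $d$ cones $B_Z\iota_x(\Can)$. A partition $\calA$ of $\Can$ into cones of $B$ gives the frame $B_\calA=\{B_Z\mid Z\in\calA\}$. As in Lemma~\ref{lem:ladders}(1), any two paths of splitting edges from $B$ to $B_\calA$ are homotopic at cost at most $|\calA|^2$.

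\begin{defn}
A set $Z$ is a \emph{common cone} of the frames $B$ and $B'$ if it is a cone of both and $B'_Z=B_Z\,g$ for some $g\in G$. We call $g$ the \emph{transition} on $Z$.
\end{defn}

In this case $B$ and $B'$ have the same cones inside $Z$. These are again common cones, and their transitions are the sections of $g$.

\begin{lem}\label{lem:common}
Let $B_0,\dots,B_n$ be the vertices of a path in $K_b$. There is a partition $\calA$ of $\Can$ into at most $b+(d-1)n$ cones that are common to all $B_i$. Along a splitting edge, all transitions are trivial. Along an $s$-edge at $f$, the transition on the cone $fs\iota_u(\Can)$ is $s|_u$, and the transitions outside $f(\Can)$ are trivial.
\end{lem}

\begin{proof}
Start with the images of the charts of $B_0$ and proceed along the path. Every cone of $B_i$ is common to $B_i$ and $B_{i+1}$, with one exception: the image of a chart that is split in this step. If this image belongs to the current partition, subdivide it. The description of the transitions follows from $fs\iota_u=f\iota_{s(u)}s|_u$.
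\end{proof}

A \emph{label path} is a path without splitting edges. The images of the charts stay fixed along it, and it reads a word on each of them. Using squares, the edges of a label path of length $\ell$ can be sorted by these images, in any prescribed order, at cost at most $\ell^2$.

\begin{prop}\label{prop:general}
Assume that $\langle S\mid R\rangle$ is a presentation of $G$, and put $\sigma=\sigma_G(Cn)$ for a sufficiently large constant $C$. Then
\[ \rho(n)\lesssim n^4\sigma^2+n^2\delta_G(C\sigma)+n\,\delta_G(n\sigma). \]
\end{prop}

\begin{proof}
Let $\gamma$ be a loop of length at most $n$ in $K_b$, and take $\calA$ from Lemma~\ref{lem:common}. Join each vertex $B$ of $\gamma$ to $B_\calA$ by splitting edges. We push each edge of $\gamma$ along these paths. A splitting edge becomes a constant path, at cost $\lesssim n^2$.

Consider an $s$-edge from $B$ to $B'$. Choose partitions $\calA_0,\calA_1,\dots,\calA_k=\calA$ such that $\calA_0$ consists of the images of the charts of $B$ and each step subdivides one cone. Then $k\lesssim n$, so all transitions on these partitions have word length at most $\sigma$. Let $\lambda_j$ be a label path from $B_{\calA_j}$ to $B'_{\calA_j}$ that reads a word of length at most $\sigma$ on each cone, with $\lambda_0$ the given edge.

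Suppose that step $j$ subdivides $Z$, and consider $\lambda_j$ followed by the splitting of $Z$. Move the splitting edge to the front. It passes each edge on another cone by a square, and each edge on $Z$ by a recursion cell. What follows it is a label path of length $\lesssim n\sigma$, which reads words of length $\lesssim\sigma$ on the $d$ new cones. By sorting and applying relators we turn this path into $\lambda_{j+1}$. The step costs $\lesssim n^2\sigma^2+\delta_G(C\sigma)$. There are $\lesssim n^2$ such steps for the whole loop.

We are left with a closed label path that reads a word of length at most $n\sigma$ on each cone of $\calA$. Sorting it costs $\lesssim n^4\sigma^2$. Each of the $\lesssim n$ words is trivial in $G$, because charts are injective. So each can be removed by at most $\delta_G(n\sigma)$ relator cells.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Proposition~\ref{prop:general} gives $\rho(n)\lesssim F(Cn)$. If $G$ is finite-state, then $\sigma_G$ is bounded, and the same estimate holds with $F(n)=n^4+n\,\delta_G(n)$. Now apply Theorem~\ref{thm:E}.
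\end{proof}

\section{Application to groups of bounded automata}

A self-similar group is \emph{contracting} if it has a finite subset that contains all sufficiently deep sections of each element. The smallest such subset is the \emph{nucleus}. It is symmetric, contains $1$ and is closed under taking sections.

Let $G$ be as in Theorem~\ref{thm:A}. Bounded automata form a group, and a self-similar group generated by finitely many of them is contracting~\cite{BN}; see also~\cite[Section~3.9]{Nek05}. Replacing $G$ by the subgroup generated by its nucleus does not change $V_d(G)$. So we may take $S$ to be the nucleus. We let $W(s,x)$ be the single letter $s|_x$, and $R$ the set of all trivial words of length at most three.

A partition $\calA$ into common cones of $B$ and $B'$ is \emph{short} if all its transitions lie in $S$. Subdivision preserves this property.

\begin{lem}\label{lem:short}
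If $B$ and $B'$ are joined by a path of length $m\ge1$ in $K_b$, then they have a short partition with $\lesssim m\log(2m)$ cones.
\end{lem}

\begin{proof}
Choose $k_0$ such that all sections at level $k_0$ of products of two elements of $S$ lie in $S$. By repeated halving, all sections at level $k_0\lceil\log m\rceil$ of a product of $m$ elements of $S$ lie in $S$.

Call $s\in S$ \emph{finitary} if all its sections at some level are trivial, and let $k_1$ be a level that works for all finitary $s$. Let $\Theta$ bound the number of vertices per level at which an element of $S$ has a non-trivial section. A finite set of pairwise incomparable words contains at most $\Theta$ words $u$ for which $s|_u$ is not finitary. Indeed, such words extend to distinct words of a common length at which $s$ has non-trivial sections.

Take $\calA$ from Lemma~\ref{lem:common}, and let $\calA^{(j)}$ be obtained by subdividing all cones $j$ times. On each cone of $\calA^{(j)}$, the transition from $B$ to $B'$ is a product of $m$ factors from $S$, one for each edge. By the previous paragraph, at most $\Theta m$ cones of $\calA^{(j)}$ have a factor that is not finitary. Hence at most $d^{k_1}\Theta m$ cones of $\calA^{(j+k_1)}$ have a non-trivial transition. For $j<k_1$ we have $|\calA^{(j)}|\lesssim m$ anyway.

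Starting from $\calA$, subdivide in each round the cones whose transition is not in $S$. There are $\lesssim m$ of them per round, and the process stops after at most $k_0\lceil\log m\rceil$ rounds.
\end{proof}

For a short partition $\calA$, let $P(B,B',\calA)$ denote a path that splits $B$ to $B_\calA$, applies each transition by a single edge, and merges $B'_\calA$ to $B'$. Any two such paths are homotopic at cost $\lesssim|\calA|^2$.

\begin{lem}\label{lem:refine}
If $\calA'$ is obtained from a short partition $\calA$ by subdivisions, then $P(B,B',\calA)$ and $P(B,B',\calA')$ are homotopic at cost $\lesssim|\calA'|^2$.
\end{lem}

\begin{proof}
To subdivide one cone, insert its splitting edge and the inverse of that edge after the label part of the path. Move the splitting edge to the front of the label part. This takes one recursion cell and at most $|\calA'|$ squares, and produces a path of the required form. There are at most $|\calA'|$ subdivisions.
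\end{proof}

\begin{lem}\label{lem:triangle}
Let $\calA_{01}$, $\calA_{12}$ and $\calA_{02}$ be short partitions for the corresponding pairs of the frames $B_0,B_1,B_2$, each with at most $M$ cones. Then
\[ P(B_0,B_1,\calA_{01})\,P(B_1,B_2,\calA_{12})\quad\text{and}\quad P(B_0,B_2,\calA_{02}) \]
are homotopic at cost $\lesssim M^2$.
\end{lem}

\begin{proof}
Two cones of one frame are nested or disjoint. So $\calA_{01}$ and $\calA_{12}$ have a common refinement by at most $2M$ cones of $B_1$, and these cones are common to all three frames. Refining it together with $\calA_{02}$ by cones of $B_0$, we obtain a partition $\calA$ with at most $3M$ cones that subdivides all three partitions.

By Lemma~\ref{lem:refine}, we may use $\calA$ for all three paths. We may also use the same splitting path at both occurrences of each $B_i$. After cancellation there remains a closed label path with three edges on each cone. We sort it and remove the three edges on each cone by relators of length at most three.
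\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
For each path of length $m$ in $K_b$, from $B$ to $B'$, fix a partition $\calA$ as in Lemma~\ref{lem:short}. For $m=1$ take the images of the charts of the higher endpoint. Let $t(m)$ be the largest cost needed to homotope such a path to $P(B,B',\calA)$. Then $t(1)\lesssim1$, and Lemma~\ref{lem:triangle} gives
\[ t(m)\le t(\lfloor m/2\rfloor)+t(\lceil m/2\rceil)+Cm^2\log^2(2m). \]
Hence $t(m)\lesssim m^2\log^2(2m)$. For a closed path all transitions are trivial, so $P(B,B,\calA)$ has area $\lesssim|\calA|^2$. We conclude that $\rho(n)\lesssim n^2\log^2(2n)$, and Theorem~\ref{thm:E} yields the upper bound.

The group $V_d(G)$ contains $\bbZ^2$, so it is not hyperbolic. Its Dehn function is therefore at least quadratic~\cite{Bowditch}.
\end{proof}

\section{Application to an action of the integers}

Let $d=2$. Identify $\Can$ with the $2$-adic integers by $w_0w_1\ldots\mapsto\sum_i w_i(2/3)^i$. Then $\iota_x(\xi)=x+\frac23\xi$. The map $a(\xi)=\xi+1$ has infinite order and satisfies $a\iota_0=\iota_1$ and $a\iota_1=\iota_0a^3$. It is thus the automorphism of Theorem~\ref{thm:B}. We take $S=\{a,a^{-1}\}$.

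The section of $a^j$ at the letter $1$ is $a^{3\lceil j/2\rceil}$. So for each $n\ge1$ there are $v\in X^n$ and an integer $m$ with
\begin{equation}\label{eq:growth}
a\,\iota_{1^n}=\iota_v\,a^m,\qquad m\ge(3/2)^n.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We have $\sigma_G(n)\le3^n$, so Theorem~\ref{thm:C} gives the upper bound. For the lower bound we construct a cochain and a loop to which~\eqref{eq:stokes} applies.

\emph{The cochain.} For a frame $B$, let $f\in B$ be the chart whose image contains the $2$-adic integer $0$. Near $f^{-1}(0)$, the map $\frac32f$ agrees with a unique affine map
\[ \varphi_B(\xi)=(2/3)^{k_B}\xi+\beta_B,\qquad k_B\in\bbZ,\ \beta_B\in\bbZ[1/6]. \]
Along an oriented edge from $B$ to $B'$, it is composed on the right with $\id$, $a^{\pm1}$, $\iota_0$ or $\iota_1$. Therefore
\begin{equation}\label{eq:steps}
k_{B'}-k_B\in\{0,1\},\qquad \beta_{B'}-\beta_B\in\{0,\pm(2/3)^{k_B}\}.
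\end{equation}
Put $\chi(B)=1$ if $k_B\le-1$ and $\beta_B\in3\bbZ[1/2]$, and $\chi(B)=0$ otherwise. By~\eqref{eq:steps}, $\chi$ can only change along an edge on which $k$ passes between $-1$ and $0$. For an oriented edge $e$ from $B$ to $B'$, define the real number
\[ \omega(e)=\bigl(\chi(B')-\chi(B)\bigr)\,\beta_B. \]
If $\chi$ is constant on a $2$-cell $\tau$, then $\omega(\partial\tau)=0$. Otherwise $k$ is uniformly bounded on $\tau$, so $\beta$ varies by a uniformly bounded amount. Since the increments of $\chi$ around $\partial\tau$ add up to zero, we get $|\omega(\partial\tau)|\lesssim1$.

\emph{The loop.} We use two operations on a frame $\{f,r\}$ of height two, each of which is a path of length two in $K_3$. A \emph{push} splits $r$ and merges $(r\iota_0,f)$. The result is $\{f',r\iota_1\}$ with $f'\iota_1=f$. An \emph{$x$-pop} splits $f$ and merges $(f\iota_{1-x},r)$. The new first chart is $f\iota_x$.

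Fix $r=\iota_1$, and let $f$ be a chart with image $\iota_0(\Can)$. Let $\alpha(f)$ be the following path from $\{f,r\}$. Perform $n$ pushes, which turn $f$ into a chart $\hat f$ with $\hat f\iota_{1^n}=f$. Replace $\hat f$ by $\hat fa^{-1}$. Then pop along the letters of $v$. By~\eqref{eq:growth}, the final first chart is
\[ \hat fa^{-1}\iota_v=fa^{-m}. \]
The final second chart depends only on the restriction of $\hat f$ to the complement of $\iota_{1^n}(\Can)$, so it is independent of $f$. Hence the initial points of $\alpha(\iota_0)$ and $\alpha(\iota_0a)$ are joined by an $a$-edge, and so are their endpoints. This gives a loop $\gamma_n$ of length $8n+4$ in $K_3$.

\emph{The evaluation.} At the start of $\alpha(\iota_0)$ we have $\varphi=\id$. The first push changes it to $\iota_1^{-1}$, for which $k=-1$ and $\beta=-3/2$. Thus $\chi$ becomes $1$, with a bounded contribution to $\omega$. Until the last splitting edge we have $k\le-1$, so $\chi$ stays equal to $1$. That edge leads to $\varphi=a^{-m}$ and contributes $m+O(1)$.

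Along $\alpha(\iota_0a)$, all the maps $\varphi$ are composed on the left with $a$. This adds $1$ to each $\beta$, so $\chi$ vanishes on the whole path. Altogether $|\omega(\gamma_n)|=m+O(1)$. By~\eqref{eq:stokes} and~\eqref{eq:growth}, we have $\Area_K(\gamma_n)\gtrsim(3/2)^n$ for large $n$. Theorem~\ref{thm:E} completes the proof.
\end{proof}

\section{Application to nilpotent groups}

Let $N$ be the simply connected free nilpotent Lie group of rank $2$ and class $c\ge2$. Its Lie algebra is graded, $\mathfrak n=\mathfrak n_1\oplus\dots\oplus\mathfrak n_c$. Let $Y_1,Y_2$ be a basis of $\mathfrak n_1$. The set $S=\{\exp(\pm Y_1),\exp(\pm Y_2)\}$ generates a lattice $G$, which is free nilpotent of class $c$. Let $\Delta$ be the automorphism of $N$ that multiplies $\mathfrak n_i$ by $2^i$. Then $\Delta(G)$ is a subgroup of $G$ of index
\begin{equation}\label{eq:index}
d=2^{\sum_i i\dim\mathfrak n_i}>2^{c+1}.
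\end{equation}

Choose representatives $r_0=1,r_1,\dots,r_{d-1}$ of $G/\Delta(G)$. The equation $gr_x=r_{g(x)}\Delta(g|_x)$ defines a self-similar action of $G$. It is faithful, since the stabilizer of $0^k$ is $\Delta^k(G)$. It is contracting, since the Carnot--Carath\'eodory norm of $g|_x$ is at most half that of $g$ plus a constant.

Define $\theta_x\colon N\to N$ by $\theta_x(y)=r_x\Delta(y)$, and let $\theta_u$ be the corresponding composition for $u\in X^*$. If $G$ acts on $N$ by left translations, then
\begin{equation}\label{eq:theta}
g\,\theta_u=\theta_{g(u)}\,g|_u.
\end{equation}
We have $\theta_u^{-1}(y)=p_u\Delta^{-|u|}(y)$ for some $p_u\in N$. The points $p_u$ lie in a bounded set, because each $\theta_x^{-1}$ halves Carnot--Carath\'eodory distances.

The grading assigns a \emph{weight} to homogeneous left-invariant forms, so that $\Delta^*$ multiplies a form of weight $i$ by $2^i$. An arbitrary form has weight at least $i$ if it is a combination, with smooth coefficients, of left-invariant forms of weights at least $i$.

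For $t\in N$, let $\eta_t$ be the segment of a one-parameter subgroup from $1$ to $t$. Let $w$ be a commutator of weight $c+1$ in the generators that is non-trivial in the free nilpotent group of class $c+1$. Following the segments $\eta_s$, it traces a loop $\ell$ in $N$.

\begin{lem}\label{lem:form}
There are a compactly supported smooth $1$-form $\alpha$ on $N$ and a number $\kappa\ne0$ such that $\mathrm d\alpha$ has weight at least $c+1$ and $\int_{p_u\ell}\alpha=\kappa$ for all $u\in X^*$.
\end{lem}

\begin{proof}
Let $\widetilde N$ be the free nilpotent Lie group of class $c+1$. Choose a functional $\lambda$ on the last layer of its Lie algebra that is non-zero on the logarithm of $w$, and view it as a left-invariant form. Then $\mathrm d\lambda$ descends to a closed left-invariant form $\Omega$ of weight $c+1$ on $N$. The path traced by $w$ in $\widetilde N$ is tangent to the kernel of $\lambda$ and can be closed up by a central segment. By Stokes' theorem, $\Omega$ has a non-zero integral $\kappa$ over a filling of $\ell$. A primitive of $\Omega$ then has integral $\kappa$ over every left translate of $\ell$.

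Multiply this primitive by a cutoff function that equals $1$ near all the loops $p_u\ell$, and call the result $\alpha$. We correct it as in Rumin's construction~\cite{Rumin}. The exterior differential is the sum of the Chevalley--Eilenberg differential $\mathrm d_0$, which acts pointwise and preserves weights, and of terms that raise the weight. Suppose that the lowest component $\zeta$ of $\mathrm d\alpha$ has weight $i\le c$. Then $\mathrm d_0\zeta=0$. By Hopf's formula, $H^2(\mathfrak n)$ is concentrated in weight $c+1$. So $\zeta=\mathrm d_0\alpha'$ for a form $\alpha'$ of weight $i$ that depends pointwise linearly on $\zeta$.

The form $\alpha'$ has compact support and vanishes near the loops $p_u\ell$, and $\mathrm d(\alpha-\alpha')$ has weight at least $i+1$. Finitely many such corrections give the required form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Contracting groups are finite-state, and $\delta_G(n)\preccurlyeq n^{c+1}$ by~\cite{GHR}. So the upper bound follows from Theorem~\ref{thm:C}.

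For the lower bound, say that $u\in X^*$ is \emph{visible at depth $j$} in a frame $B$ if $f\iota_v=\iota_ug$ for some $f\in B$, $v\in X^j$ and $g\in G$. These data are determined by $B$ and $u$, and we set
\[ \psi_{B,u}=g\,\theta_v^{-1}\colon N\to N. \]
This map is $\Delta^{-j}$ followed by a left translation. By~\eqref{eq:theta}, an $s$-edge at $f$ changes it to $\psi_{B,u}\,s$. If $j\ge1$, splitting $f$ changes it to $\psi_{B,u}\,\theta_x$, where $x$ is the first letter of $v$. Moves at other charts do not change it. Along an edge, traversed in either direction, visibility can only be lost by splitting $f$ when $j=0$.

Define a cochain $\omega_u$ as follows. Let $e$ be a move at the chart $f$ above such that $u$ is visible at both ends of $e$. Then $\omega_u(e)$ is the integral of $\alpha$ along $\psi_{B,u}\circ\eta_s$ for an $s$-edge, and along $\psi_{B,u}\circ\eta_{r_x}$ for a splitting edge. In both cases the path joins the values of $\psi(1)$ at the two ends of $e$. On all other edges, $\omega_u$ is zero. The values of $\omega_u$ are uniformly bounded.

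Let $\tau$ be a $2$-cell. Then $\omega_u(\partial\tau)=0$ unless $u$ is visible through an active chart at some vertex of $\tau$. In that case, let $j$ be the least depth at which this happens. For each $j$ there are $\lesssim d^j$ such words $u$. We claim that
\[ |\omega_u(\partial\tau)|\lesssim2^{-j(c+1)}. \]
This is clear for $j=0$. For $j\ge1$, the word $u$ is visible at all vertices of $\tau$. The paths of integration then form a loop, which is a left translate of the image under $\Delta^{-j}$ of one of finitely many loops. Fix fillings of these loops. Since $\mathrm d\alpha$ is bounded and has weight at least $c+1$, the claim follows from Stokes' theorem.

Now fix $k$ and put $\omega=\sum_{u\in X^k}\omega_u$. There are only $d^k$ summands, so~\eqref{eq:index} gives
\[ |\omega(\partial\tau)|\lesssim\sum_{j\le k}d^j2^{-j(c+1)}+d^k2^{-k(c+1)}\lesssim d^k2^{-k(c+1)}. \]

Replace each letter of $w$ by its $2^k$-th power, and read the resulting word from the frame $\{\id\}$. This is a loop $\gamma_k$ of length $\lesssim2^k$ in $K_1$, which traces $\Delta^k(\ell)$ in $N$. Every $u\in X^k$ is visible at each vertex $\{g\}$ of $\gamma_k$, with $\psi_{\{g\},u}=\theta_u^{-1}g$. Hence $\omega_u(\gamma_k)$ is the integral of $\alpha$ along $\theta_u^{-1}\Delta^k(\ell)=p_u\ell$, which is $\kappa$. So $\omega(\gamma_k)=d^k\kappa$, and~\eqref{eq:stokes} yields $\Area_K(\gamma_k)\gtrsim2^{k(c+1)}$. The lower bound now follows from Theorem~\ref{thm:E}.
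\end{proof}

\begin{thebibliography}{99}

\bibitem{Alonso} J. M. Alonso, \emph{In\'egalit\'es isop\'erim\'etriques et quasi-isom\'etries}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{311} (1990).

\bibitem{BMS} G. Baumslag, C. F. Miller III and H. Short, \emph{Isoperimetric inequalities and the homology of groups}, Invent. Math. \textbf{113} (1993).

\bibitem{BM} J. Belk and F. Matucci, \emph{R\"over's simple group is of type $F_\infty$}, Publ. Mat. \textbf{60} (2016).

\bibitem{BKPTW} A. Berger, W. Kuszmaul, A. Polak, J. Tidor and N. Wein, \emph{Memoryless worker-task assignment with polylogarithmic switching cost}, arXiv:2008.10709.

\bibitem{Birget} J.-C. Birget, \emph{The groups of Richard Thompson and complexity}, Internat. J. Algebra Comput. \textbf{14} (2004).

\bibitem{BN} I. Bondarenko and V. Nekrashevych, \emph{Post-critically finite self-similar groups}, Algebra Discrete Math. (2003), no.~4.

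\bibitem{Bowditch} B. H. Bowditch, \emph{A short proof that a subquadratic isoperimetric inequality implies a linear one}, Michigan Math. J. \textbf{42} (1995).

\bibitem{Farley} D. S. Farley, \emph{Finiteness and CAT(0) properties of diagram groups}, Topology \textbf{42} (2003).

\bibitem{Gersten} S. M. Gersten, \emph{Dehn functions and $l_1$-norms of finite presentations}, Algorithms and classification in combinatorial group theory, Springer, 1992.

\bibitem{GHR} S. M. Gersten, D. F. Holt and T. R. Riley, \emph{Isoperimetric inequalities for nilpotent groups}, Geom. Funct. Anal. \textbf{13} (2003).

\bibitem{Guba00} V. S. Guba, \emph{Polynomial isoperimetric inequalities for Richard Thompson's groups $F$, $T$, and $V$}, Algorithmic problems in groups and semigroups, Birkh\"auser, 2000.

\bibitem{Guba06} V. S. Guba, \emph{The Dehn function of Richard Thompson's group $F$ is quadratic}, Invent. Math. \textbf{163} (2006).

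\bibitem{Lorrain} A. Lorrain, \emph{The Dehn function of Thompson's group $V$ is at most sextic}, arXiv:2608.03813.

\bibitem{Migliorini} M. Migliorini, \emph{Thompson's group $T$ has quadratic Dehn function}, preprint, 2024.

\bibitem{Nek04} V. Nekrashevych, \emph{Cuntz--Pimsner algebras of group actions}, J. Operator Theory \textbf{52} (2004).

\bibitem{Nek05} V. Nekrashevych, \emph{Self-similar groups}, Math. Surveys Monogr. 117, Amer. Math. Soc., 2005.

\bibitem{Nek18} V. Nekrashevych, \emph{Finitely presented groups associated with expanding maps}, Geometric and cohomological group theory, Cambridge Univ. Press, 2018.

\bibitem{Pittet} C. Pittet, \emph{Isoperimetric inequalities for homogeneous nilpotent groups}, Geometric group theory (Columbus, 1992), de Gruyter, 1995.

\bibitem{Roever} C. E. R\"over, \emph{Constructing finitely presented simple groups that contain Grigorchuk groups}, J. Algebra \textbf{220} (1999).

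\bibitem{Rumin} M. Rumin, \emph{Differential geometry on C-C spaces and application to the Novikov--Shubin numbers of nilpotent Lie groups}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{329} (1999).

\bibitem{Scott} E. A. Scott, \emph{A construction which can be used to produce finitely presented infinite simple groups}, J. Algebra \textbf{90} (1984).

\bibitem{SWZ} R. Skipper, S. Witzel and M. C. B. Zaremsky, \emph{Simple groups separated by finiteness properties}, Invent. Math. \textbf{215} (2019).

\bibitem{Stein} M. Stein, \emph{Groups of piecewise linear homeomorphisms}, Trans. Amer. Math. Soc. \textbf{332} (1992).

\bibitem{Weis} J. Weis, \emph{Polynomial filling functions of sublevel sets in CAT(0) cube complexes}, arXiv:2610.06276.

\bibitem{Zaremsky} M. C. B. Zaremsky, \emph{Finitely presented simple groups with at least exponential Dehn function}, arXiv:2305.15176.

\end{thebibliography}

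\end{document}
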